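\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Cx}{\mathbb C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fc}{\mathfrak c}
\newcommand{\lap}{\lessapprox}
\newcommand{\gap}{\gtrapprox}
\newcommand{\dist}{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Multiparameter averages over ellipsoids]{Sharp $L^p$ maximal bounds for averages over ellipsoids of arbitrary orientation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the maximal function given by the averages over all ellipsoids in $\R^n$ which have a given center and bounded eccentricity. We prove that this $n(n+1)/2$-parameter maximal function is bounded on $L^p$ if and only if $p>5/2$ when $n=3$, and if and only if $p>2$ when $n\ge4$. For $n\ge 4$ we also determine, up to the boundary, the range of the $L^p$--$L^q$ estimates for the local maximal operator. The proofs are based on counting highly tangent ellipsoids. Lee--Lee--Oh's planar smoothing estimate is used to remove an $\epsilon$-loss.
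\end{abstract}

\maketitle

\section{Introduction}
By the theorems of Stein \cite{St} and Bourgain \cite{B}, the spherical maximal function is bounded on $L^p(\R^n)$ exactly when $p>n/(n-1)$. Sharp results for families of surfaces with several independent parameters are mostly recent. Lee--Lee \cite{LL} obtained the optimal range $p>2$ for a two-parameter family of tori in $\R^3$. For axis-parallel ellipsoids, Lee--Lee--Oh \cite{LLO2} proved the first nontrivial bounds in dimensions $n\ge3$, and Hickman--Zahl \cite{HZ} extended the range to $p>2$, which is sharp for $n=3$. The sharp range $p>(n+1)/(n-1)$ for $n\ge4$ is due to Chen \cite{Ch} and, independently, to J.~B. Lee, S. Lee, and J. Oh \cite{LLO3}.

The largest family which the sphere generates by linear maps consists of all centered ellipsoids. In the plane it gives the elliptic maximal function of Erdo\u{g}an \cite{E}. Lee--Lee--Oh \cite{LLO} proved its boundedness for $p>12$, and Zahl \cite{Z} reached the conjectured range $p>4$. There is by now a general theory for multiparameter families of plane curves \cite{Z, CGY, CCG}. For $n\ge 3$, the method of rotations and the planar theorem give boundedness for $p>4$. We are not aware of any better result. In this paper we find the sharp range in every dimension $n\ge 3$.

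\subsection*{Ellipsoidal maximal function}
Let $\sigma$ be the normalized measure on the unit sphere $\mathbb S\subset\R^n$. For $T\in \mathrm{GL}_n(\R)$ and $f\in C_c(\R^n)$, we set
\[ \mathcal A_Tf(x)=\int f(x-T\omega)\,d\sigma(\omega).\]
We fix $\kappa>1$ and consider
\[ \cM f(x)=\sup_{\|T\|\|T^{-1}\|\le\kappa}|\mathcal A_Tf(x)|.\]
The size and the orientation of the ellipsoids are arbitrary. A bound on the eccentricity is necessary: without it the ellipsoids degenerate to line segments, and Besicovitch sets rule out every $p<\infty$.

\begin{thm}\label{global}
Let $n\ge3$. The maximal operator $\cM$ is bounded on $L^p(\R^n)$ if and only if
\[ p>p_n:=\max\Big\{2,\ \frac{n+2}{n-1}\Big\}.\]
That is, the range is $p>5/2$ for $n=3$ and $p>2$ for $n\ge4$.
\end{thm}

For $n=2$ the formula gives Zahl's exponent $4$. The exponent $(n+2)/(n-1)$ comes from ellipsoids which osculate a sphere at one point, and the exponent $2$ from ellipsoids which touch a sphere along a hyperplane section. Unlike the critical exponents for spheres and axis-parallel ellipsoids, $p_n$ does not tend to $1$ as $n\to\infty$.

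\subsection*{Localized maximal function}
For a compact set $\mathbb J\subset\mathrm{GL}_n(\R)$, let
\[\cM_cf(x)=\sup_{T\in\mathbb J}|\mathcal A_Tf(x)|.\]
The next theorem is the counterpart of the $L^p$ improving estimates of Schlag \cite{Sch} and Schlag--Sogge \cite{SS} for circles and spheres.

\begin{thm}\label{local}
Let $n\ge4$. Set $P_1=(\frac12,\frac1{2n-2})$ and $P_2=(\frac n{2n+1},\frac1{2n+1})$, and let $\mathcal Q$ be the open quadrangle with vertices $(0,0)$, $(\frac12,\frac12)$, $P_1$, $P_2$. If $(1/p,1/q)\in\mathcal Q$, then
\begin{equation}\label{pq}
\|\cM_cf\|_{L^q}\lesssim\|f\|_{L^p}.
\end{equation}
\end{thm}

When $\mathbb J$ has nonempty interior, \eqref{pq} fails outside $\overline{\mathcal Q}$ and on the edge $p=2$. We do not settle the two remaining off-diagonal edges, nor the off-diagonal range for $n=3$.

\subsection*{Counting tangent ellipsoids}
We follow the combinatorial approach of Marstrand \cite{M}, Kolasa--Wolff \cite{KW}, and Schlag \cite{Sch}, in which one estimates how many circles can be tangent to a few given ones.

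For $n\ge4$, the neighborhoods of two ellipsoids have a large intersection only if the pencil they span comes close to a quadric of rank one. The ellipsoids related in this way to two given ones have centers near a curve, and this gives Theorem \ref{local}. Bounds on such intersections were the main tool of \cite{HZ} in the axis-parallel case.

For $n=3$ there are further degenerate contacts, and the $L^2$ estimate fails by a power of the thickness. We sort the ellipsoids into caps, inside which they have nearly the same $2$-jet. Within a cap we count the ellipsoids which are nearly tangent to eight given ones, allowing complex points of tangency. The caps themselves are counted by means of the ellipsoids which osculate two given ones. Both counts use semialgebraic sections to bound the volume of a projection, a device we take from Katz--Rogers \cite{KR}.

\subsubsection*{Organization of the paper}
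In Section \ref{sec2} we reduce the estimates in Theorems \ref{global} and \ref{local} to a multiplicity estimate and prove some preparatory lemmas. The multiplicity estimate is proved in Section \ref{sec3} for $n\ge4$ and in Section \ref{sec4} for $n=3$. Section \ref{sec5} contains the examples which show sharpness.

\subsection*{Notation}
We identify an ellipsoid $E$ with the pair $(x,A)$, where $A$ is positive definite and $E$ is the zero set of
\[Q_E(y)=\langle A(y-x),y-x\rangle-1.\]
Thus $\mathbb S=(0,I)$, and $|E-E'|$ is the distance between the parameters. We set $E^\delta=\{|Q_E|\le\delta\}$. A quadratic polynomial on $\R^n$ is identified with a symmetric matrix of size $n+1$, and an affine function with a vector in $\R^{n+1}$. The singular values of a matrix are $s_1\ge s_2\ge\cdots$.

We write $A\lesssim B$ if $A\le CB$, and $A\lap B$ if $A\le C(\log1/\delta)^CB$. The two-sided versions are $\sim$ and $\approx$. Constants may depend on $\epsilon$, except in exponents of the form $C\epsilon$. The number $\delta$ is dyadic and small depending on $\epsilon$. All sets and choices are understood to be measurable.

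\section{Reduction to multiplicity estimates}\label{sec2}
Let $\mathbb K$ be a compact set of positive definite matrices. Let $X$ be a subset of a unit cube, and suppose that an ellipsoid $E_x=(x,A(x))$ with $A(x)\in\mathbb K$ is given for each $x\in X$. We set
\[X(y)=\{x\in X: y\in E_x^\delta\}.\]

\begin{prop}\label{mult}
Let $(p,q)=(\frac52,\frac52)$ if $n=3$, and let $(p,q)$ be $(2,2n-2)$ or $(\frac{2n+1}n,2n+1)$ if $n\ge4$. Then, for any $\epsilon>0$ and $\Lambda>0$,
\begin{equation}\label{e:mult}
|\{y:|X(y)|\ge\Lambda\delta\}|\lesssim\delta^{-\epsilon}\Lambda^{-p'}|X|^{p'/q'}.
\end{equation}
\end{prop}

We first derive the maximal estimates from this.

\subsection{Proof of the estimates in Theorems \ref{global} and \ref{local}}
Let
\[\mathfrak M_\delta f(x)=\sup_{E=(x,A),\,A\in\mathbb K}\delta^{-1}\int_{E^\delta}|f|.\]
After linearization and duality, \eqref{e:mult} is a restricted weak type $(p,q)$ bound for $\mathfrak M_\delta$ on a unit cube. If $n\ge 4$, it implies the same bound for $(2,2)$, since $|X|\le1$. The operator is local and $p\le q$, so we may sum over unit cubes. Real interpolation among these bounds and the $L^\infty$ bound gives
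\begin{equation}\label{Mdelta}
\|\mathfrak M_\delta f\|_q\lesssim\delta^{-\epsilon}\|f\|_p
\end{equation}
if $p_n<p=q<\infty$, or if $n\ge4$ and $(1/p,1/q)\in\mathcal Q$.

To remove the loss we use the following result \cite[Section 2.2]{LLO}. In $\R^2$, if $\widehat g$ is supported in $\{|\xi|\sim2^j\}$ and $j\ge1$, then
\begin{equation}\label{planar}
\big\|\sup_T|\mathcal A_Tg|\big\|_{L^{20}(\R^2)}\lesssim2^{-cj}\|g\|_{L^{20}(\R^2)}
\end{equation}
for some $c>0$, where the supremum is over all ellipses with semiaxes in $[1,2]$. By finitely many linear changes of variables, \eqref{planar} holds for any compact set of $T$.

For a two-dimensional subspace $\pi\subset\R^n$, let $\sigma_{A,\pi}$ be the measure on the ellipse $\{y\in\pi:\langle Ay,y\rangle=1\}$ which is a linear image of normalized arc length on the unit circle. We set
\[\tilde\sigma_A=\int\sigma_{A,\pi}\,d\pi,\qquad \mathfrak Nf=\sup_{A\in\mathbb K}|f*\tilde\sigma_A|,\]
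where $d\pi$ is the invariant probability measure. Projecting radially onto $\mathbb S$, we see that $\tilde\sigma_A$ is comparable to the image of $\sigma$ under $T$ when $A=(TT^t)^{-1}$. Hence $\cM_cf\lesssim\mathfrak N|f|$ for a suitable $\mathbb K$.

Let $f_j$ be the Littlewood--Paley piece of $f$ with $|\xi|\sim2^j$, and let $j\ge1$. We decompose $f_j$ smoothly and dyadically according to the length of the projection of $\xi$ to $\pi$. By \eqref{planar} and Fubini's theorem, the pieces where this length exceeds $2^{j/2}$ contribute $O(2^{-cj/2}\|f\|_{20})$ to $\|\mathfrak Nf_j\|_{20}$. The remainder $g_\pi$ satisfies $\int\|g_\pi\|_p^p\,d\pi\lesssim2^{-j}\|f\|_p^p$ for $p=2$ by Plancherel's theorem, and so for $p=20$ by interpolation with $L^\infty$. The planar maximal operator is bounded on $L^{20}$ by \eqref{planar}. Therefore $\|\mathfrak Nf_j\|_{20}\lesssim2^{-cj}\|f\|_{20}$ with a new $c>0$.

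We also have $\mathfrak Nf_j\lesssim\mathfrak M_{2^{-j}}(\Phi_j*|f|)$, where $\Phi_j(x)=2^{jn}(1+2^j|x|)^{-n-1}$. Thus interpolation with \eqref{Mdelta} yields
\begin{equation}\label{decay}
\|\mathfrak Nf_j\|_q\lesssim2^{-cj}\|f_j\|_p,\qquad c=c(p,q)>0,
\end{equation}
for all $p,q$ as in \eqref{Mdelta}. Summing over $j$, and using Young's inequality for the low frequencies, we obtain Theorem \ref{local}.

For Theorem \ref{global}, let $f\ge0$, and let $\mathfrak N^k$ be $\mathfrak N$ with the ellipsoids dilated by $2^{-k}$. For a suitable $\mathbb K$ we have
\[\cM f\lesssim \sup_{k\in\mathbb Z}\mathfrak N^kf\lesssim M_{HL}f+\sum_{j\ge1}\Big(\sum_k(\mathfrak N^kf_{j+k})^p\Big)^{1/p},\]
where $M_{HL}$ is the Hardy--Littlewood maximal operator. Since $\sum_k\|f_k\|_p^p\lesssim\|f\|_p^p$ for $p\ge2$, scaling and \eqref{decay} show that $\cM$ is bounded on $L^p$ for $p>p_n$. \qed

\subsection{Localization}
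Fix a small $\epsilon>0$, and let $\fE=\{E:|E-\mathbb S|\le C\delta^\epsilon\}$. We set $b=2+\epsilon$ if $n=3$, and $b=\epsilon$ if $n\ge4$. The next proposition is proved in Sections \ref{sec3} and \ref{sec4}.

\begin{prop}\label{main}
Suppose that $X$ lies in a cube $\fq$ of side $r\in[\delta^{1-\epsilon},1]$, and that $E_x\in\fE$ for all $x\in X$. Let $Y\subset B(-e_n,C\delta^\epsilon)$. Suppose that for each $y\in Y$ there is a set $X_y\subset X(y)$ with $|X_y|\sim\Lambda\delta r^{b-\epsilon}$ and
\begin{equation}\label{frost}
|X_y\cap B(x,\theta r)|\lesssim\theta^b|X_y|,\qquad x\in\R^n,\quad \delta^\epsilon\le\theta\le1.
\end{equation}
Then $r^{b-\epsilon}\Lambda^{p'}|Y|\lap|X|^{p'/q'}$ for $(p,q)$ as in Proposition \ref{mult}.
\end{prop}

\begin{proof}[Proof of Proposition \ref{mult}]
It suffices to prove \eqref{e:mult} with $\delta^{-C\epsilon}$ in place of $\delta^{-\epsilon}$. We split the parameters $(x,A(x))$ and the points $y$ into $O(\delta^{-C\epsilon})$ sets of diameter $\delta^\epsilon$. After an affine map of bounded distortion, we may assume that $E_x\in\fE$ and $y\in B(-e_n,C\delta^\epsilon)$. Splitting once more, we may assume that $X$ lies in a dyadic unit cube.

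By Chebyshev's inequality, the left side of \eqref{e:mult} is $O(|X|/\Lambda)$. So we may assume that $\Lambda\ge\delta^{-3\epsilon}$ if $n=3$. Since $q\le np$, we may likewise assume that $\Lambda\ge\delta^{-3\epsilon}|X|^{1-1/n}$ if $n\ge4$.

Fix $y$ with $|X(y)|\ge\Lambda\delta$. We run a standard stopping time through $r=\delta,2\delta,\dots,1$. Whenever the part of $X(y)$ which remains in a dyadic cube $\fq$ of side $r$ has measure at least $\Lambda\delta r^b/2$, we remove that part and call it $X_{y,\fq}$. At the end, less than $\Lambda\delta/2$ remains.

Since $|X\cap\fq|\le\min(r^n,r|X|^{1-1/n})$, our assumption on $\Lambda$ forces $r\ge\delta^{1-\epsilon}$ for every selected cube. By construction $|X_{y,\fq}|\sim\Lambda\delta r^b$, and $X_{y,\fq}$ satisfies \eqref{frost}. In particular, the sum of $r^b$ over the selected cubes is $\gtrsim1$.

Let $Y_\fq$ be the set of $y$ for which $\fq$ is selected. We apply Proposition \ref{main} to $X\cap\fq$ and $Y_\fq$, with $\Lambda r^\epsilon$ in place of $\Lambda$. Up to a constant, the left side of \eqref{e:mult} is at most
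\[\sum_\fq r(\fq)^b|Y_\fq|\lap\delta^{-C\epsilon}\Lambda^{-p'}\sum_\fq|X\cap\fq|^{p'/q'}\lap\delta^{-C\epsilon}\Lambda^{-p'}|X|^{p'/q'}.\qedhere\]
\end{proof}

\subsection{Preparatory lemmas}
We call a set or a map \emph{tame} if it is semialgebraic and its complexity is bounded in terms of $n$. We use the following standard facts (see \cite{BCR}). Sets defined from tame sets by a first order formula of bounded length are tame. A tame set has $O(1)$ connected components. A tame surjection has a tame section, and a tame map is smooth outside a tame null set. A tame curve in a cube of side $r$ is covered by $O(1+r/w)$ balls of radius $w$.

A tame map $\Psi:U\to\R^k$, $U\subset\R^k$, has $O(1)$ regular points in each fiber. So the area formula gives
\begin{equation}\label{area}
|U|\lesssim J^{-1}|\Psi(U)|\qquad\text{if } |\det D\Psi|\ge J \text{ a.e. on }U.
\end{equation}

The first lemma is proved by the classical computation of the singular integral of two quadratic forms.

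\begin{lem}\label{sublevel}
Let $E$ be close to $\mathbb S$, and let $R$ be a real quadratic polynomial such that $s_1(R-\lambda Q_E)\,s_2(R-\lambda Q_E)\gtrsim1$ for all $\lambda\in\R$. Then the surface measure of $\{y\in E:|R(y)|\le\eta\}$ is $O(\eta\log^2(2+1/\eta))$ if $n\ge4$, and $O(\eta^{2/3})$ if $n=3$.
\end{lem}

\begin{proof}
We may assume that $E=\mathbb S$ and $\eta<1/2$. Regard $R$ and $Q=Q_{\mathbb S}$ as quadratic forms on $\R^{n+1}$. For all sufficiently small $\eta'>0$, the measure in question is at most a constant times
\[\frac1{\eta'}\int_{\R^{n+1}}\exp\big(-|v|^2-(Q(v)/\eta')^2-(R(v)/\eta)^2\big)\,dv.\]
We apply Fourier inversion to the last two Gaussians, write the dual variables as $-\lambda t$ and $t$, and integrate in $v$. This gives the bound
\[C\eta\int e^{-\eta^2t^2/4}I(t)\,dt,\qquad I(t)=|t|\int\prod_{j=1}^{n+1}\big(1+|t|s_j(R-\lambda Q)\big)^{-1/2}d\lambda.\]

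Consider the finite set which consists of the eigenvalues of the quadratic part $B$ of the polynomial $R$ and the real parts of the roots of $\det(R-\lambda Q)$. Let $\theta$ be the distance from $\lambda$ to this set. Since $B-\lambda I$ is a submatrix of $R-\lambda Q$, we have $s_j\ge\theta$ for $j\le n$. Also, $\prod_js_j\ge\theta^{n+1}$. If $n\ge4$, it follows that
\[I(t)\lesssim\int_0^\infty\frac{|t|\,d\theta}{(1+|t|\max(1,\theta))(1+|t|\theta)}\lesssim\frac{\log(2+|t|)}{1+|t|}.\]
If $n=3$, then $I(t)\lesssim|t|\int_0^\infty(|t|^3\theta+t^4\theta^4)^{-1/2}d\theta\lesssim|t|^{-2/3}$. Integration in $t$ finishes the proof.
\end{proof}

From now on we use the measure $d\fm=\delta^{-1}dy$ in the variable $y$, so that $\fm(E^\delta)\sim1$.

\begin{lem}\label{pigeon}
Let $\mu$ be a constant multiple of Lebesgue measure. Suppose that $X_y\subset X(y)$ and $\mu(X_y)\lesssim\vartheta$ for $y\in Y$, and that $M:=\vartheta\,\fm(Y)\ge\delta^{10}\mu(X)$. Let $\cT$ be a set of triples $(y,x,x')$ with $x,x'\in X_y$, which is symmetric in $x,x'$ and has measure $\gap\vartheta M$. Then there are $\beta>0$ and subsets $Z_0\subset Z$ and $Z'$ of $X$ with the following properties, where $\nu=\mu(Z)$.

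$(a)$ $\beta\nu\approx M$, $\mu(Z_0)\approx\nu$, and $\mu(Z')\lap\nu$.

$(b)$ $\fm\{y\in Y:x\in X_y\}\sim\beta$ for $x\in Z$.

$(c)$ For $x\in Z_0$, the set $\cT_x=\{(y,x')\in Y\times Z':(y,x,x')\in\cT\}$ has measure $\approx\beta\vartheta$.
\end{lem}

\begin{proof}
Let $\beta(x)=\fm\{y\in Y:x\in X_y\}$. Then $\beta(x)\lesssim1$ and $\int\beta(x)\,d\mu\lesssim M$. The triples for which $\beta(x)$ or $\beta(x')$ is less than $\delta^{11}$ have measure $O(\delta\vartheta M)$. So there are $\beta,\beta'$ such that the triples with $x\in Z=\{\beta(\cdot)\sim\beta\}$ and $x'\in Z'=\{\beta(\cdot)\sim\beta'\}$ have measure $\gap\vartheta M$. By symmetry we may take $\beta\le\beta'$.

We have $\beta\nu\lesssim M$ and $\beta'\mu(Z')\lesssim M$. Each $\cT_x$, $x\in Z$, has measure $O(\beta\vartheta)$. Hence $\beta\nu\gap M$, and the average measure of $\cT_x$ over $Z$ is $\approx\beta\vartheta$. We let $Z_0$ be the set where this measure is at least half the average.
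\end{proof}

Suppose that $x\in Z_0$ and that $(y,x')$ is drawn at random from $\cT_x$. By $(b)$ and $(c)$, for all sets $\Omega$ and $B$,
\begin{gather}
\mathbb P(y\in\Omega)\lap\beta^{-1}\fm(\Omega\cap E_x^\delta),\qquad \mathbb P(x'\in B)\lap\vartheta^{-1}\sup_y\mu(X_y\cap B),\label{prob1}\\
\mathbb P(x'\in B)\lap(\beta\vartheta)^{-1}\mu(B)\,\sup_{x'}\fm\{y:(y,x,x')\in\cT\}.\label{prob2}
\end{gather}

\section{Multiplicity estimates for $n\ge4$}\label{sec3}
In this section we prove Proposition \ref{main} for $n\ge4$.

\subsection{Pairs of ellipsoids}
Let $E,E'\in\fE$ have centers $x,x'\in\fq$ with $|x-x'|\gtrsim r$. We say that the pair has type $(t,\rho)$ if
\[|E-E'|\sim t,\qquad \delta+\inf_\lambda s_2(Q_E-\lambda Q_{E'})\sim\rho.\]
Then $t\gtrsim r$ and $\rho\lesssim t$. Since $Q_{E'}$ is nondegenerate, the infimum is attained at some $\lambda=1+O(t)$. So the definition is symmetric up to constants.

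Comparing the gradients and the values at $x$, and then the quadratic parts, we see that $s_1(Q_E-\lambda Q_{E'})\gtrsim t$ for all $\lambda$. Thus, if $\rho\ll t$, there is an affine function $\ell$ such that
\begin{equation}\label{rankone}
Q_E=\lambda Q_{E'}+\iota\ell^2+O(\rho),\qquad\lambda\sim1,\quad\iota=\pm1,\quad\|\ell\|^2\sim t.
\end{equation}
Set $\hat\ell=\ell/\|\ell\|$. We note that
\begin{equation}\label{band}
|\hat\ell|\lesssim(\rho/t)^{1/2}\ \text{ on }E^\delta\cap E'^\delta,\qquad\fm\{y\in E^\delta:|\hat\ell(y)|\le\theta\}\lesssim\theta.
\end{equation}

Every pair of type $(t,\rho)$ satisfies
\begin{equation}\label{inter}
\fm(E^\delta\cap E'^\delta)\lap\delta(t\rho)^{-1/2}.
\end{equation}
Indeed, if $\rho\lesssim\delta$, this follows from \eqref{band}. If $\rho\gg\delta$, we apply Lemma \ref{sublevel} with $R=(t\rho)^{-1/2}Q_E$ on each of the ellipsoids $\{Q_{E'}=c\}$, $|c|\le\delta$.

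\begin{lem}\label{two}
Let $\rho\ll t$. Let $E^1,E^2\in\fE$ have centers $x^1,x^2\in\fq$ with $|x^1-x^2|\gap r$. Consider the ellipsoids $E\in\fE$, centered in $\fq$, which satisfy \eqref{rankone} with $E'=E^i$ and some $\lambda_i,\iota_i,\ell_i$, for $i=1,2$. Let $\angle$ be the angle between the lines spanned by $\ell_1$ and $\ell_2$.

$(a)$ The centers of those with $\angle\lesssim(\rho/t)^{1/2}$ have measure $\lap r(t\rho)^{(n-1)/2}$.

$(b)$ If $\theta\ge C(\rho/t)^{1/2}$ with $C$ large, the centers of those with $\angle\ge\theta$ have measure $\lesssim r(\rho/\theta)^{n-1}$.
\end{lem}

\begin{proof}
Let $E=(x,A)$. In the case $(a)$, $\ell_2$ is within $O(\rho^{1/2})$ of a multiple of $\ell_1$. Taking the gradient of \eqref{rankone} at $x^i$, we find that both vectors $A(x^i-x)$ are within $O((t\rho)^{1/2})$ of multiples of $\nabla\ell_1$. So the distance from $x$ to the line through $x^1,x^2$ is $\lap(t\rho)^{1/2}$. This proves $(a)$.

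For $(b)$, we fix the signs $\iota_i$. Dividing by $\lambda_1$ and rescaling $\ell_i$, we have
\[\lambda Q_{E^2}-Q_{E^1}=\iota_1\ell_1^2-\iota_2\ell_2^2+O(\rho).\]
Fix one such ellipsoid. Let $L$ be its form $\iota_1\ell_1^2-\iota_2\ell_2^2$, and let $V$ be the plane spanned by its $\ell_1,\ell_2$. We subtract its equation from that of any other $E$. The right side has rank at most $4$ up to $O(\rho)$, whereas $s_5(Q_{E^2})\gtrsim1$. Hence the two values of $\lambda$ differ by $O(\rho)$, and
\begin{equation}\label{L}
\iota_1\ell_1^2-\iota_2\ell_2^2=L+O(\rho).
\end{equation}
Apply these matrices to the vectors orthogonal to $V$. Since $\angle\ge\theta$, we see that $\ell_i$ is within $O(\zeta)$ of its projection $m_i$ to $V$, where $\zeta=\rho/(t^{1/2}\theta)\ll t^{1/2}\theta$. In particular, $|m_1\wedge m_2|\gtrsim t\theta$.

For $m\in V$, let $g(m)$ be the $2\times2$ determinant of $\iota_1m^2-L$ on $V$. It is a quadratic polynomial in $m$ with $\nabla^2g=O(t)$. By \eqref{L} we have $\iota_1m_1^2-L=\iota_2m_2^2+O(\rho)$. So $g(m_1)=O(t\rho)$, and
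\[|\nabla g(m_1)|=2|m_2||m_1\wedge m_2|+O(\rho t^{1/2})\gtrsim t^{3/2}\theta.\]
Thus $g$ has a zero $m$ within $O(\zeta)$ of $m_1$, and
\[\lambda_1^{-1}Q_E=Q_{E^1}+\iota_1m^2+O(\rho/\theta).\]
Therefore $x$ is within $O(\rho/\theta)$ of the critical point of $Q_{E^1}+\iota_1m^2$. As $m$ runs over the conic $\{g=0\}$, these critical points lie on a tame curve. This proves $(b)$.
\end{proof}

\subsection{Proof of Proposition \ref{main} for $n\ge4$}
Let $\mu$ be Lebesgue measure and $\vartheta=\Lambda\delta$, so that $M=\Lambda|Y|$. If $M<\delta^{10}|X|$, the desired estimate follows from $\Lambda\lesssim|X|/\delta$. So we assume $M\ge\delta^{10}|X|$.

By \eqref{frost}, at least half of the pairs in $X_y$ satisfy $|x-x'|\gtrsim r$. Thus, for some $(t,\rho)$, Lemma \ref{pigeon} applies to the set $\cT$ of the triples for which $(E_x,E_{x'})$ has type $(t,\rho)$. Set
\[\eta=\beta\Lambda(t\rho)^{1/2},\qquad w=\min\{(t\rho)^{1/2},\rho/\beta\}.\]
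By \eqref{prob2} and \eqref{inter}, we have $\mathbb P(x'\in B)\lap|B|/\eta$. Taking $B=Z'$ gives $\eta\lap\nu$. We claim that
\begin{equation}\label{claim}
\eta^2\lap\nu rw^{n-1}.
\end{equation}
If $\rho\gtrsim t$, then $w\gtrsim r$, and \eqref{claim} is clear since $\nu\le r^n$.

Let $\rho\ll t$. For $x\in Z_0$, draw $(y^1,x^1)$ and $(y^2,x^2)$ independently from $\cT_x$. Let $\ell_i$ be given by \eqref{rankone} for $(E_x,E_{x^i})$, and let $K$ be a large power of $\log1/\delta$. By \eqref{prob1}, \eqref{frost}, and \eqref{band}, with probability at least $1/2$ we have
\[|x^1-x^2|\ge r/K,\qquad|\hat\ell_1(y^2)|\ge\beta/K.\]
Since $|\hat\ell_2(y^2)|\lesssim(\rho/t)^{1/2}$, it follows that $\angle+(\rho/t)^{1/2}\gtrsim\beta/K$.

Put $\theta=\max\{C(\rho/t)^{1/2},c\beta/K\}$ with a small $c>0$, so that $\rho/\theta\lap w$. Either $\angle\ge\theta$, or $\angle<\theta=C(\rho/t)^{1/2}$. In both cases, Lemma \ref{two} places $x$ in a set of measure $\lap rw^{n-1}$ which depends only on $x^1,x^2$. So the triples $(x,x^1,x^2)\in Z_0\times Z'\times Z'$ which arise have measure $\lap\nu^2rw^{n-1}$. Since $x^1$ and $x^2$ have densities $\lap1/\eta$, this measure is also $\gap\nu\eta^2$. This proves \eqref{claim}.

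Since $r\le1$ and $r\lesssim t$, we have
\[rw^{n-1}\lesssim\min\{(t\rho)^{(n-1)/2},\ \beta^{-1}(t\rho)^{n/2}\}.\]
We multiply \eqref{claim} by the $(n-3)$-th and the $(n-2)$-th power of $\eta\lap\nu$, respectively. The powers of $t\rho$ cancel, and we get
\[(\beta\Lambda)^{n-1}\lap\nu^{n-2},\qquad\beta^{n+1}\Lambda^n\lap\nu^{n-1}.\]
Finally, $\beta\nu\approx\Lambda|Y|$ and $\nu\le|X|$. Therefore
\[\Lambda^2|Y|\lap|X|^{\frac{2n-3}{n-1}},\qquad\Lambda^{\frac{2n+1}{n+1}}|Y|\lap|X|^{\frac{2n}{n+1}}.\]
These are the two required estimates. \qed

\section{Multiplicity estimate for $n=3$}\label{sec4}
In this section we prove Proposition \ref{main} for $n=3$. We set
\[d\mu=r^{-3}dx,\qquad\delta_r=\delta/r\le\delta^\epsilon,\qquad\vartheta=\Lambda\delta_r.\]
Then $\mu(X)\le1$ and $\mu(X_y)\sim\vartheta$, and we have to show that
\begin{equation}\label{goal}
\vartheta\,\fm(Y)\lap\Lambda^{-2/3}\mu(X).
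\end{equation}
By a $\theta$-slab we mean the $\theta r$-neighborhood of a plane, where $\delta^\epsilon\le\theta\le1$. By \eqref{frost},
\begin{equation}\label{slab}
\mu(X_y\cap B)\lesssim\theta^\epsilon\vartheta\qquad\text{for every $\theta$-slab }B.
\end{equation}
We write $x=(\bar x,x_3)$ and $y=(u,y_3)$. For $y\in Y$, the point $u$ lies in $\mathbb D=\{|u|\le C\delta^\epsilon\}$.

\subsection{Contact of two ellipsoids}
Near $-e_3$, an ellipsoid $E\in\fE$ is the graph of a function $\phi_E$. This function extends holomorphically to $\{w\in\Cx^2:|w|<1/2\}$, and it is tame and analytic in $(E,w)$. For $E,E'\in\fE$ with centers $x,x'\in\fq$, we set
\[F=(\phi_{E'}-\phi_E)/r,\qquad a=(\bar x'-\bar x)/r.\]
We write $j^kF=(\partial^\alpha F)_{|\alpha|\le k}$.

\begin{lem}\label{jets}
Let $u,v\in\R^2$, where $|u|$ is at most a small constant and $|v|\lesssim1$. Then
\begin{gather}
\sup_{|w|<1/2}|F(w)|\lesssim r^{-1}|x'-x|+|j^2F(u)|,\label{size}\\
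\partial_v^3F(u)=-3|v|^2a\cdot v+O\big((\delta^\epsilon+|u|)r^{-1}|x'-x|+|j^1F(u)|+|\nabla^2F(u)v|\big).\label{cubic}
\end{gather}
\end{lem}

\begin{proof}
If $B$ is symmetric and the restriction of $\langle By,y\rangle$ to $\mathbb S$ has zero $2$-jet at $-e_3$, then $B=0$. So the map $E\mapsto(x,j^2\phi_E(0))\in\R^9$ has an invertible differential at $\mathbb S$. Hence $E\mapsto(x,j^2\phi_E(u))$ is bi-Lipschitz near $\mathbb S$, uniformly for small $u$. This gives \eqref{size}.

Let $\phi=\phi_E$, $y=(u,\phi(u))$, $T_v=(v,\partial_v\phi)$, and $z=\langle A(y-x),e_3\rangle$. Differentiating $Q_E(y)=0$ three times, we get
\[\langle AT_v,y-x\rangle=0,\quad\langle AT_v,T_w\rangle=-z\,\partial_v\partial_w\phi,\quad3\langle AT_v,e_3\rangle\partial_v^2\phi=-z\,\partial_v^3\phi.\]
We have $y-x=T_w+\zeta e_3$ with $w=u-\bar x$ and $\zeta=\phi-x_3-\nabla\phi\cdot w$. The first two identities give $\zeta\langle AT_v,e_3\rangle=z\,\partial_v\partial_w\phi$. Therefore
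\[\partial_v^3\phi=-3\,\frac{\langle\nabla^2\phi\,v,v\rangle\,\langle\nabla^2\phi\,v,u-\bar x\rangle}{\phi-x_3-\nabla\phi\cdot(u-\bar x)}.\]
The right side is a smooth function of $x$, $u$, $v$, $j^1\phi$, and $\nabla^2\phi\,v$. At $x=0$, $u=0$, $j^1\phi=(-1,0)$, $\nabla^2\phi\,v=v$, its gradient in $x$ is $(-3|v|^2v,0)$. Now \eqref{cubic} follows from the mean value theorem.
\end{proof}

For $|u|\lesssim\delta^\epsilon$ and $k\in\R^2$, polarization of \eqref{cubic} gives
\begin{equation}\label{third}
\partial_k\nabla^2F(u)=-(a\cdot k)I-a\otimes k-k\otimes a+O\big((\delta^\epsilon+|j^2F(u)|)|k|\big).
\end{equation}
The main term has size $\sim|a||k|$. Suppose that $\delta^\epsilon+h\ll|a|$. Composing $\nabla^2F$ with a tame section of a projection and using \eqref{area}, we obtain
\begin{equation}\label{proj}
\big|\mathrm{proj}\,\{|u|\lesssim\delta^\epsilon:|j^2F(u)|\lesssim h\}\big|\lesssim h/|a|
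\end{equation}
for the projection to any line.

We call the pair $(E,E')$ \emph{admissible} at $u\in\mathbb D$ if
\[|F(u)|\le C\delta_r,\qquad|a|\ge c_1,\qquad\dist\big(\nabla^2F(u),\R\,a\otimes a\big)\ge c_1|\nabla^2F(u)|.\]
If $c_1=c_1(\epsilon)$ is small, then for each $y\in Y$ the pairs in $X_y$ which are admissible at $u$ have measure $\gtrsim\vartheta^2$.

To see this, note that all pairs in $X_y$ satisfy the first condition. By \eqref{slab}, for half of the triples in $X_y$ the points $\bar x^1,\bar x^2,\bar x^3$ span a triangle of area $\gtrsim r^2$. The three matrices $a\otimes a$ given by its sides are then uniformly linearly independent. On the other hand, the three Hessians $\nabla^2F(u)$, taken cyclically, add up to zero. So the third condition cannot fail for all three pairs.

The next lemma classifies admissible contacts by two parameters.

\begin{lem}\label{contact}
The set of points at which $(E,E')$ is admissible is a union of sets $U(h,\tau)$, with dyadic $h,\tau\in[\delta,1]$, which are symmetric in $E,E'$ and have the following properties.

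$(a)$ $|U(h,\tau)|\lap\delta_rh^{-1}\tau^{-1/2}$.

$(b)$ If $h<1$ and $u\in U(h,\tau)$, then $|\partial^\alpha F(u)|\lesssim h^{3-|\alpha|}$ for $|\alpha|\le2$.

$(c)$ If $\tau<1$ and $u\in U(h,\tau)$, there is $w\in\Cx^2$, $|w|\le1/4$, such that
\[|w-u|\lesssim\tau h,\qquad\nabla F(w)=0,\qquad|F(w)|\lesssim(\tau h)^3.\]
\end{lem}

\begin{proof}
We successively choose constants $c_1\gg c_2\gg c_3\gg c_4$. We split the admissible set into $\lap1$ tame pieces, and assign $(h,\tau)$ to each piece. First, we fix the dyadic size
\[H\sim\delta_r^{1/3}+|\nabla F(u)|^{1/2}+|\nabla^2F(u)|.\]
Let $h=H$ if $H\le c_2$, and $h=1$ otherwise. Then $H\gtrsim h$, and $(b)$ holds. The projections of the piece have length $O(h)$. This follows from \eqref{proj} if $h<1$, and is trivial if $h=1$.

The points with $|\nabla F(u)|\ge c_3h^2$ have area $O(h\cdot\delta_r/h^2)$, by \eqref{area} on the lines parallel to an axis. If $\delta_r\ge c_3h^3$, the whole piece has area $O(h^2)=O(\delta_r/h)$. In both cases we put $\tau=1$.

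At the remaining points $|\nabla^2F(u)|\sim H$. After one of three fixed rotations, we may assume $|\partial_1^2F(u)|\sim H$. By \eqref{size}, $F$ and its derivatives are $O(H/h)$. Thus the function $w\mapsto F(u+hw)/(Hh^2)$ is holomorphic and bounded for $|w|\le1/4$. At the origin its gradient is $O(c_3)$, and its second derivative in $w_1$ has size $\sim1$.

By the implicit function theorem, the equation $\partial_1F(\gamma(s),s)=0$ has a unique solution near $u_1$ for complex $s$ with $|s-u_2|\le ch$, where $c$ does not depend on $c_3$. It is real for real $s$, and $|\gamma'|\lesssim1$. Set
\[f(s)=F(\gamma(s),s),\qquad\tilde u=(\gamma(u_2),u_2),\qquad v=(\gamma'(u_2),1).\]
Then $|\tilde u-u|\lesssim c_3h^2/H$, $|f^{(4)}|\lesssim H/h^2$, and
\begin{equation}\label{morse}
|F(u)-f(u_2)|\sim H|u-\tilde u|^2,\qquad|\partial_1F(u)|\sim H|u-\tilde u|.
\end{equation}
Differentiating the equation for $\gamma$, we also get
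\[\nabla^2F(\tilde u)v=(0,f''(u_2)),\qquad f'''(u_2)=\partial_v^3F(\tilde u).\]

The curve $\{\partial_1F=0\ne\partial_1^2F\}$ is a union of $O(1)$ graphs over the $u_2$-axis. We split according to the graph which contains $\tilde u$, so that $f$ is a single tame function on each piece. Let
\[\ell=\delta_r^{1/3}+|f(u_2)|^{1/3}+|f'(u_2)|^{1/2}+|f''(u_2)|,\qquad\ell_*=\min(\ell,c_3h).\]
We split according to the dyadic size of $\ell_*$, and according to whether $\ell\le c_3h$. We claim that
\begin{equation}\label{f3}
|f'''(u_2)|\gtrsim1\qquad\text{if }\ell\le c_3h.
\end{equation}
Indeed, $j^2F(\tilde u)-j^2F(u)=O(c_3h)$. Hence $|\nabla^2F(u)v|\lesssim c_3H$, and $\nabla^2F(u)$ is within $O(c_3H)$ of a multiple of $v^\perp\otimes v^\perp$. Admissibility forces $|a\cdot v|\gtrsim c_1^2$. The error term of \eqref{cubic} at $\tilde u$ is $O(c_3)$, so \eqref{f3} follows.

Let $I$ be the projection of the piece to the $u_2$-axis. Then $|I|\lesssim\ell_*$. This follows from \eqref{f3} and $|f''|\le\ell$ if $\ell\le c_3h$, and from $|I|\lesssim h$ otherwise. At each point of $I$, one of the inequalities $\delta_r+|f|\gtrsim\ell_*^3$, $|f'|\gtrsim\ell_*^2$, $|f''|\gtrsim\ell_*$ holds. Each of them defines a union of $O(1)$ intervals. Considering $z\ll\ell_*^3$ and $z\gtrsim\ell_*^3$ separately, we obtain
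\[|\{s\in I:\delta_r+|f(s)|\le z\}|\lesssim(z/\ell_*)^{1/2},\qquad z>0.\]
By \eqref{morse}, the part of the piece with a given $u_2$ has length $\lesssim\delta_rH^{-1/2}(\delta_r+|f(u_2)|)^{-1/2}$. Summing over the dyadic values of $\delta_r+|f|$, we see that the piece has area $\lap\delta_r(H\ell_*)^{-1/2}$.

We put $\tau=1$ if $H\ell_*\ge c_4h^2$, and $\tau\sim H\ell_*/h^2$ otherwise. Then $(a)$ holds. In the second case $\ell_*=\ell\lesssim\tau h$, and it remains to verify $(c)$.

Let $J=|f'''(u_2)|\gtrsim1$. Consider the Taylor expansion of $f'$ on the circle $|s-u_2|=C\ell J^{-1/2}$. The quadratic term has modulus $C^2\ell^2/2$, and the rest is $O((C+C^3c_4)\ell^2)$. We take $C$ large and then $c_4$ small. By Rouch\'e's theorem, $f'$ has a zero $s_*$ inside the circle. Since $|f'|\lesssim\ell^2$ there, we have $|f(s_*)|\lesssim\ell^3$. By \eqref{morse}, $|u-\tilde u|\lesssim(\ell^3/H)^{1/2}\lesssim\ell$. Thus $w=(\gamma(s_*),s_*)$ satisfies $(c)$.
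\end{proof}

\subsection{Decomposition into caps}
For each $y\in Y$ there is a pair $(h,\tau)$ such that the set
\[G_y=\{(x,x')\in X_y\times X_y:u\in U(h,\tau)\text{ for }(E_x,E_{x'})\}\]
has measure $\gap\vartheta^2$. Splitting $Y$, we may assume that $(h,\tau)$ does not depend on $y$.

Let $h<1$. We cover $\mathbb D$ by dyadic squares $\omega$ of side $h$, and fix points $u_\omega\in\omega\cap\mathbb D$. A \emph{cap} over $\omega$ is a pair $\fc=(\omega,k)$ with $k\in\mathbb Z^6$. We set
\[X_\fc=\Big\{x\in X:\big|\big(r^{-1}h^{|\alpha|-3}\partial^\alpha\phi_{E_x}(u_\omega)\big)_{|\alpha|\le2}-k\big|\le C\Big\}.\]
Each $x$ belongs to $O(1)$ caps over each square. By \eqref{size} and Taylor's theorem, the bounds in Lemma \ref{contact} $(b)$ at one point of $\omega$ imply the same bounds on all of $\omega$. So, if $C$ is large and $u\in\omega$, each pair in $G_y$ lies in a common cap over $\omega$. If $h=1$, we use a single cap $\fc$, with $X_\fc=X$ and a unit square $\omega\supset\mathbb D$.

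Fix $y\in Y$ with $u\in\omega$, and let $g_\fc$ be the measure of $G_y\cap(X_\fc\times X_\fc)$. Summing over the caps over $\omega$, we have $\sum g_\fc\gap\vartheta^2$ and $\sum g_\fc^{1/2}\lesssim\vartheta$. Hence $g_\fc\gap\vartheta^2$ for some $\fc$, to which we assign $y$. This partitions $Y$ into sets $Y_\fc$. Let $M_\fc=\vartheta\,\fm(Y_\fc)$.

\begin{prop}\label{onecap}
If $M_\fc>\delta^{10}\mu(X_\fc)$, there is a set $Z_\fc\subset X_\fc$ such that
\begin{equation}\label{spread}
\mu(Z_\fc\cap B)\lap\theta^\epsilon\mu(Z_\fc)\qquad\text{for every $\theta$-slab }B,
\end{equation}
and $M_\fc\lap\Lambda^{-2/3}\mu(Z_\fc)^{29/18}$.
\end{prop}

\begin{prop}\label{allcaps}
If the sets $Z_\fc\subset X_\fc$ satisfy \eqref{spread}, then $\sum_\fc\mu(Z_\fc)^{11/7}\lap\mu(X)$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{main} for $n=3$]
We have $\sum_\fc\mu(X_\fc)\lesssim\delta^{-2}\mu(X)$ and $\Lambda\lesssim1/\delta$. So the caps with $M_\fc\le\delta^{10}\mu(X_\fc)$ make an acceptable contribution to \eqref{goal}. For the other caps we combine the two propositions, using $\mu(Z_\fc)\le1$ and $29/18>11/7$. This gives $\sum_\fc M_\fc\lap\Lambda^{-2/3}\mu(X)$, which is \eqref{goal}.
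\end{proof}

\subsection{Proof of Proposition \ref{onecap}}
For $w\in\Cx^2$, let $L_E(w):\Cx^9\to\Cx$ be the complex linear extension of the differential of $E\mapsto\phi_E(w)$. Let $L_E(w^1,\dots,w^k)$ be the matrix with rows $L_E(w^i)$. Recall that $s_8(L)\ge\Theta$ if and only if every two-dimensional subspace of $\Cx^9$ contains a unit vector $e$ with $|Le|\ge\Theta$.

The following takes the place of Marstrand's three circle lemma.

\begin{lem}\label{eight}
Let $E^1,\dots,E^8\in\fE$ and $\Delta,\Theta>0$. Let $W\subset\fq$ be the set of centers of those $E\in\fE$ for which there are $w^i\in\Cx^2$, $|w^i|\le1/4$, satisfying
\[\nabla(\phi_E-\phi_{E^i})(w^i)=0,\qquad|(\phi_E-\phi_{E^i})(w^i)|\le r\Delta,\qquad 1\le i\le 8,\]
and $s_8(L_E(w^1,\dots,w^8))\ge\Theta$. Then $\mu(W)\lesssim(\Delta/\Theta)^2$.
\end{lem}

\begin{proof}
Choose a tame section $x\mapsto(E(x),w^1(x),\dots,w^8(x))$ over $W$. Define $\psi:W\to\Cx^8$ by $\psi_i(x)=(\phi_{E(x)}-\phi_{E^i})(w^i(x))$. Since the $w^i$ are critical points, $D\psi=L_E(w^1,\dots,w^8)\,DE$ almost everywhere. Since $E(x)$ has center $x$, we have $|DE\,e|\ge|e|$ for $e\in\Cx^3$.

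Hence the complexification of any plane in $\R^3$ contains a unit vector $e$ with $|D\psi\,e|\ge\Theta$. Taking the real or the imaginary part of $e$, we see that $s_2(D\psi)\ge\Theta/2$ when $D\psi$ is viewed as a real $16\times3$ matrix. So one of its $2\times2$ minors is $\gtrsim\Theta^2$. We split $W$ accordingly, and apply \eqref{area} to the two components of $\psi$ in the minor together with the remaining coordinate of $x$. This gives $|W|\lesssim\Theta^{-2}(r\Delta)^2r$.
\end{proof}

The condition on $s_8$ holds with positive probability when the points of contact are spread out.

\begin{lem}\label{sample}
Let $E\in\fE$, and let $\omega$ be a square of side $h$. Let $(u,w)$ be a random pair such that $u\in\omega\cap\mathbb D$ has density at most $1/\beta_0$, $w\in\Cx^2$, $|w|\le1/4$, and $|w-u|\le\ell$. Suppose that $\beta_0\ge C\ell h$ with $C$ large. Then, with probability at least $1/180$, eight independent copies satisfy
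\[s_8(L_E(w^1,\dots,w^8))\gtrsim\beta_0^{3/2}.\]
\end{lem}

\begin{proof}
Take ten copies. The ten functionals $L_E(w^i)$ are linearly dependent, so one of them is a combination of the others with coefficients of modulus at most $1$. By symmetry, the tenth has this property with probability at least $1/10$. Thus, with probability at least $1/20$, the first nine copies satisfy
\begin{equation}\label{nine}
\mathbb P_{(u,w)}\Big(|L_E(w)e|\le\sum_{i\le9}|L_E(w^i)e|\ \text{ for all }e\in\Cx^9\Big)\ge\frac1{20}.
\end{equation}
We show that \eqref{nine} implies $s_8(L_E(w^1,\dots,w^9))\gtrsim\beta_0^{3/2}$.

Let $R_e$ be the derivative of $Q_E$ with respect to the parameters in the direction $e$. It is a quadratic polynomial, and $|L_E(w)e|\sim|R_e(w,\phi_E(w))|$. The map $e\mapsto R_e$ is injective modulo $Q_E$, because $R_e$ vanishes at the center of $E$. We claim that every two-dimensional subspace of $\Cx^9$ contains a unit vector $e$ such that
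\begin{equation}\label{far}
\inf_{\lambda\in\R}s_2(\operatorname{Re}R_e-\lambda Q_E)\gtrsim1.
\end{equation}
By compactness, it is enough to find $e$ for which the infimum is positive. The polynomials $\operatorname{Re}R_e$ form a real vector space of dimension at least $2$ modulo $Q_E$. Suppose that two independent elements have rank one modulo $Q_E$. Then their sum is congruent to a form $L$ of rank $2$. Since $Q_E$ has rank $4$, every $L-\lambda Q_E$ has rank at least $2$. This proves the claim.

Fix $e$ as in \eqref{far}, and set $\eta=\sum_{i\le9}|L_E(w^i)e|$. We map $E$ affinely to $\mathbb S$ and project stereographically from $e_3$. This gives a holomorphic coordinate $\zeta(w)$, which is bi-Lipschitz and real on real points. In this coordinate
\[R_e(w,\phi_E(w))=g(\zeta)/(1+\zeta\cdot\zeta)^2,\]
where $g$ is a polynomial of degree at most $4$ and $|1+\zeta\cdot\zeta|\sim1$.

For a polynomial $g_1$ of degree at most $4$ in one variable, the real points where $|g_1'|>|g_1|/\ell_1$ lie within $4\ell_1$ of its roots. We use this for $g$ and all its derivatives, on the lines parallel to the axes, with $\ell_1$ a large multiple of $\ell$. Outside a set of $u\in\omega\cap\mathbb D$ of area $O(\ell h)$, we obtain $|\partial^\alpha g|\le\ell_1^{-|\alpha|}|g|$ at $\zeta(u)$ for all $\alpha$. For such $u$, Taylor's formula gives $|g(\zeta(u))|\le2|g(\zeta(w))|$.

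The exceptional set has probability at most $1/40$. So \eqref{nine} shows that $|R_e(u,\phi_E(u))|\lesssim\eta$ on a set of real $u$ of area at least $\beta_0/40$. By \eqref{far} and Lemma \ref{sublevel}, $\beta_0\lesssim\eta^{2/3}$. This proves the lower bound for nine copies.

Finally, let $z$ be a unit left singular vector of the $9\times9$ matrix for $s_9$, and delete a row $i$ with $|z_i|\ge1/3$. On $z^\perp$, this decreases norms by at most a constant factor. So the remaining eight rows have $s_8\gtrsim\beta_0^{3/2}$. By symmetry, the first eight rows have this property with probability at least $1/180$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{onecap}]
We apply Lemma \ref{pigeon} to $X_\fc$, $Y_\fc$, the sets $X_y\cap X_\fc$, and the triples with $(x,x')\in G_y$. Put $Z_\fc=Z$. For a $\theta$-slab $B$, \eqref{slab} gives
\[\beta\mu(Z\cap B)\lesssim\int_{Y_\fc}\mu(X_y\cap B)\,d\fm\lesssim\theta^\epsilon M_\fc.\]
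Since $M_\fc\approx\beta\nu$, this proves \eqref{spread}. It remains to show that
\begin{equation}\label{beta}
\beta\lap\Lambda^{-2/3}\nu^{11/18}.
\end{equation}
Note that $\beta\lesssim h^2$, because $Y_\fc$ lies over $\omega$.

Let $x\in Z_0$, and draw $(y,x')$ from $\cT_x$. By \eqref{prob1}, $u$ has density at most $1/\beta_0$ for some $\beta_0\approx\beta$. By \eqref{prob2} and Lemma \ref{contact} $(a)$,
\[\mathbb P(x'\in B)\lap\mu(B)/\eta,\qquad\eta:=\beta\Lambda h\tau^{1/2}.\]
In particular, $\eta\lap\nu$. If $\tau=1$ or $\beta_0\lesssim\tau h^2$, then $\beta^{3/2}\Lambda\lap\eta\lap\nu$. This gives \eqref{beta} because $\nu\le1$.

Otherwise, Lemma \ref{sample} applies to $E_x$, with $\ell\sim\tau h$ and $w$ given by Lemma \ref{contact} $(c)$. Draw eight independent copies $(y^i,x^i)$. With probability at least $1/180$, the point $x$ belongs to the set $W$ in Lemma \ref{eight}, where $E^i=E_{x^i}$, $\Delta\sim(\tau h)^3$, and $\Theta\sim\beta_0^{3/2}$. We estimate the measure of these tuples $(x,x^1,\dots,x^8)\in Z_0\times(Z')^8$ from below and from above, and get
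\[\nu\eta^8\lap\nu^8(\tau h)^6\beta^{-3}.\]
Multiplying by $\eta^4\lap\nu^4$, we obtain $\eta^{12}\lap\nu^{11}(\tau h)^6\beta^{-3}$. The powers of $\tau$ cancel, so
\[\beta^{15}h^6\Lambda^{12}\lap\nu^{11}.\]
Since $\beta^3\lesssim h^6$, \eqref{beta} follows.
\end{proof}

\subsection{Proof of Proposition \ref{allcaps}}
Let $K$ be a large power of $\log1/\delta$. For a unit vector $v\in\R^2$ and $a,a'\in\R^2$, we set
\[\Gamma_v(a,a')=(3a_1^2-a_2^2)\,a_1'a_2'+(3a_1'^2-a_2'^2)\,a_1a_2,\]
where the coordinates are taken in the basis $v,v^\perp$. For fixed $a$, this is a quadratic form in $a'$ of norm $\sim|a|^2$.

\begin{lem}\label{osc}
Let $E^1,E^2\in\fE$ have centers $x^1,x^2\in\fq$, and let $d_0\ge K^6h$. For $E=(x,A)\in\fE$, put $F_i=(\phi_E-\phi_{E^i})/r$ and $a^i=(\bar x-\bar x^i)/r$. Let $W\subset\fq$ be the set of centers of those $E$ for which there are $u^1,u^2\in\mathbb D$ satisfying
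\[|\partial^\alpha F_i(u^i)|\lesssim h^{3-|\alpha|},\qquad|\alpha|\le2,\quad i=1,2,\]
and $u^2-u^1=dv$, where $d\ge d_0$, $|v|=1$, and $|\Gamma_v(a^1,a^2)|\gtrsim K^{-4}$. We also require $|a^1|,|a^2|\ge1/K$. Then $\mu(W)\lesssim K^{11}(h/d_0)^3$.
\end{lem}

\begin{proof}
Fix $x_3$, and choose a tame section $\bar x\mapsto(E,u^1,u^2)$ over the corresponding slice of $W$. The map
\[\Psi=\big(h^{|\alpha|-3}\partial^\alpha F_i(u^i)\big)_{|\alpha|\le2,\ i=1,2}\in\R^{12}\]
is tame and bounded. At a point where the section is smooth, let a dot denote the derivative in the direction $re$, $e\in\R^2$. Set $S=\dot\phi_E/r$, $N=|\dot\Psi|$, and $\theta=h/d\le K^{-6}$. We claim that
\begin{equation}\label{widths}
|e|\lesssim K^5\theta N,\qquad|e\cdot\xi|\lesssim K^6\theta^2N
\end{equation}
for a unit vector $\xi$ which does not depend on $e$. Given this, some $2\times2$ minor of the differential of $\Psi$ with respect to $\bar x/r$ is $\gtrsim K^{-11}(d_0/h)^3$. The lemma then follows from \eqref{area} and integration in $x_3$.

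Let $\mathcal P$ be the eight-dimensional space spanned by the polynomials in $w\in\R^2$ of degree at most $2$, together with $w_1|w|^2$ and $w_2|w|^2$. Define $g\in\mathcal P$ by
\[g(w)=\sum_{|\alpha|\le2}\frac{\partial^\alpha S(u^1)}{\alpha!}(dw)^\alpha-\frac{d^3}2|w|^2e\cdot w.\]
Passing to the limit in Lemma \ref{jets}, we may replace $F$ by $S$ and $(x'-x)/r$ by $(e,0)$. Since $h\le d\lesssim\delta^\epsilon$, this gives
\begin{equation}\label{model}
S(u^1+dw)=g(w)+O(\delta^\epsilon\|g\|)\quad\text{in }C^2(\{|w|\le1\}).
\end{equation}

By the chain rule,
\[|\partial^\alpha S(u^i)+\nabla\partial^\alpha F_i(u^i)\cdot\dot u^i|\le h^{3-|\alpha|}N,\qquad|\alpha|\le2.\]
The case $|\alpha|=2$ and \eqref{third} show that $|\dot u^i|\lesssim K(hN+d^{-2}\|g\|)$. The cases $|\alpha|\le1$ then give
\begin{equation}\label{Sigma}
\Sigma:=\sum_{i=1,2}\big(|S(u^i)|+d|\nabla S(u^i)|\big)\lesssim K(dh^2N+\theta\|g\|).
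\end{equation}
The functional $\Pi_a(B)=3|a|^2\operatorname{tr}B-4\langle Ba,a\rangle$ annihilates the main term in \eqref{third}. So the case $|\alpha|=2$ also yields
\begin{equation}\label{Pi}
d^2|\Pi_{a^i}(\nabla^2S(u^i))|\lesssim d^2hN+K\delta^\epsilon\|g\|.
\end{equation}

We now use coordinates in which $v=(1,0)$. The elements of $\mathcal P$ whose $1$-jets vanish at $0$ and $v$ are spanned by $w_2^2$ and $w_2(|w|^2-w_1)$. In this basis, the functionals $\Pi_{a^1}(\nabla^2g(0))$ and $\Pi_{a^2}(\nabla^2g(v))$ have determinant $-16\,\Gamma_v(a^1,a^2)$. Hence
\[\|g\|\lesssim K^4\big(|j^1g(0)|+|j^1g(v)|+|\Pi_{a^1}(\nabla^2g(0))|+|\Pi_{a^2}(\nabla^2g(v))|\big).\]
By \eqref{model}--\eqref{Pi}, we get $\|g\|\lesssim K^5(d^2hN+(\theta+\delta^\epsilon)\|g\|)$. The last term can be absorbed, so $\|g\|\lesssim K^5d^2hN$. Since $d^3|e|\lesssim\|g\|$, this proves the first inequality in \eqref{widths}. It also shows that $\Sigma\lesssim K^6dh^2N$.

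For the second inequality we use an exact identity. Let
\begin{gather*}
y^i=(u^i,\phi_E(u^i)),\qquad\mathbf n^i=(-\nabla\phi_E(u^i),1),\qquad\zeta_i=\mathbf n^i\cdot(y^i-x),\\
D_1=\mathbf n^1\cdot(y^2-y^1),\qquad D_2=\mathbf n^2\cdot(y^1-y^2).
\end{gather*}
Then $\mathbf n^i=\zeta_iA(y^i-x)$, and so $D_i=\zeta_i(\langle A(y^1-x),y^2-x\rangle-1)$. Hence $D_1\zeta_2=D_2\zeta_1$ for all $E,u^1,u^2$.

We differentiate this identity in $E$, keeping $u^1,u^2$ fixed. The derivative of $D_i$ is $O(r\Sigma)$, and that of $\zeta_i$ is $r\nabla\phi_E(u^i)\cdot e+O(r\Sigma/d)$. Since $D_i\sim d^2$, we obtain $|e\cdot\Xi|\lesssim\Sigma$, where
\[\Xi=D_1\big(\nabla\phi_E(u^2)-\nabla\phi_E(u^1)\big)+(D_1-D_2)\nabla\phi_E(u^1).\]
The first term has size $\sim d^3$. The second is $O(\delta^\epsilon d^3)$, because $D_1-D_2=O(d^3)$. So the second inequality in \eqref{widths} holds with $\xi=\Xi/|\Xi|$.
\end{proof}

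\begin{proof}[Proof of Proposition \ref{allcaps}]
We may assume $h<1$. The caps with $\mu(Z_\fc)\le\delta^{10}$ contribute $O(\mu(X))$, so we may also assume that $\mu(Z_\fc)\sim\nu$ for all the caps considered. For dyadic $m$, let $X^{(m)}$ be the set of $x$ which belong to $\sim m$ of the sets $Z_\fc$. It suffices to show that
\begin{equation}\label{Xm}
m\,\mu(X^{(m)})\lap\nu^{-4/7}\mu(X).
\end{equation}
By \eqref{spread}, we can choose $K$ so that a $K^{-1}$-slab contains at most one tenth of any $Z_\fc$. Since \eqref{Xm} is trivial for $m\le K^{13}$, we assume $m>K^{13}$. If $X^{(m)}$ is nonempty, many squares meet $\mathbb D$, so $h\lesssim\delta^\epsilon$.

Let $x\in X^{(m)}$, and set $d_0=cm^{1/2}h$ with a small $c>0$. There are $\gtrsim m^2$ pairs of caps $\fc,\fc'$ with $x\in Z_\fc\cap Z_{\fc'}$ whose squares satisfy $|u_\omega-u_{\omega'}|\ge d_0$. Fix such a pair, and let $v$ be the direction of $u_{\omega'}-u_\omega$.

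For nine tenths of the points $x^1\in Z_\fc$ we have $|a^1|\ge1/K$. For each of them there are two lines $l,l'$ through the origin such that
\[|\Gamma_v(a^1,a')|\gtrsim K^{-2}\dist(a',l)\dist(a',l').\]
So eight tenths of the points $x^2\in Z_{\fc'}$ satisfy $|\Gamma_v(a^1,a^2)|\gtrsim K^{-4}$ and $|a^2|\ge1/K$. For these $x^1,x^2$, the point $x$ belongs to the set $W$ in Lemma \ref{osc} with $E^i=E_{x^i}$.

By \eqref{proj}, if $|a^i|\ge1/K$, then $x$ and $x^i$ lie in a common cap over at most $O(K^2)$ squares. Therefore, for each $x\in X^{(m)}$, the pairs $(x^1,x^2)$ with $x\in W$ have measure $\gtrsim K^{-4}(m\nu)^2$. Lemma \ref{osc} and Fubini's theorem now give
\[\mu(X^{(m)})(m\nu)^2\lap\mu(X)^2m^{-3/2}.\]
Hence $\mu(X^{(m)})\lap\mu(X)\min(1,\nu^{-2}m^{-7/2})\le\mu(X)\nu^{-4/7}m^{-1}$, which is \eqref{Xm}.
\end{proof}

\section{Sharpness of the results}\label{sec5}
Let $\mathbb J$ have nonempty interior. We show that \eqref{pq} can hold only if
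\[({\bf a})\ p>2,\qquad({\bf b})\ p>\frac{n+2}{n-1},\qquad({\bf c})\ p\le q\le np,\qquad({\bf d})\ 1+\frac{n-1}q\ge\frac3p.\]
Since $\kappa>1$, $\cM$ dominates such an operator $\cM_c$. So $({\bf a})$ and $({\bf b})$ complete the proof of Theorem \ref{global}. The conditions $({\bf a})$, $({\bf c})$, and $({\bf d})$ give the four edges of $\mathcal Q$.

After a linear change of variables, we may assume that $\cM_c$ includes the averages over all ellipsoids $(x,A)$ with $A$ near $I$. Let $Q(y)=|y|^2-1$. The functions below are increasing limits of functions in $C_c$, so they may be used to test \eqref{pq}.

\subsection{Tangency along a hyperplane section}
For $e\in\mathbb S$ and small $t>0$, consider the ellipsoid
\begin{equation}\label{ex1}
Q(y)+t(e\cdot y-1/2)^2=0.
\end{equation}
Its center is $te/(2+2t)$, so the centers fill a punctured ball. Let $f=|Q|^{-1/2}(\log1/|Q|)^{-1}$ on $\{0<|Q|<1/2\}$, and $f=0$ elsewhere. Then $f\in L^p$ for $p\le2$. On \eqref{ex1}, $f$ is comparable to $(|z|\log1/|z|)^{-1}$ for small $z=e\cdot y-1/2$, with constants depending on $t$. This is not integrable, so $\cM_cf=\infty$ on an open set. Thus $({\bf a})$ is necessary.

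For $({\bf d})$, let $f$ be the characteristic function of $\{|Q|<C\delta,\ |y_n-1/2|<C\delta^{1/2}\}$, so that $\|f\|_p\sim\delta^{3/(2p)}$. If $|e-e_n|\le\delta^{1/2}$, the average of $f$ over \eqref{ex1} is $\gtrsim\delta^{1/2}$. The corresponding centers have measure $\sim\delta^{(n-1)/2}$. Letting $\delta\to0$ gives $({\bf d})$.

For $({\bf c})$, translation invariance forces $p\le q$. If $f$ is the characteristic function of $\{|Q|<\delta\}$, then $\cM_cf\gtrsim1$ on $B(0,c\delta)$. This gives $q\le np$.

\subsection{Osculation at a point}
Write $y=(u,y_n)$. For small $(a,t)\in\R^{n-1}\times\R$, consider the ellipsoid
\[Q(y)+(y_n+1)\big(a\cdot u+t(y_n+1)\big)=0.\]
Its center is $(-a/2,-t)+O(|a|^2+t^2)$, so the centers fill a neighborhood of the origin. On this ellipsoid, near $-e_n$, we have $y_n+1\sim|u|^2$, and hence $|Q(y)|<|u|^3$ for $u\ne0$. This is the higher dimensional form of the example in \cite{E}.

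Let $f(y)=|u|^{1-n}(\log1/|u|)^{-1}$ on $\{|Q(y)|<|u|^3,\ |u|<1/2,\ y_n<0\}$, and $f=0$ elsewhere. The integral of $f$ over each of these ellipsoids diverges. On the other hand,
\[\|f\|_p^p\sim\int_0^{1/2}s^{n+1-(n-1)p}(\log1/s)^{-p}\,ds,\]
which is finite for $p\le(n+2)/(n-1)$. This proves $({\bf b})$.

\begin{thebibliography}{99}

\bibitem{BCR} J. Bochnak, M. Coste, M.-F. Roy, \emph{Real algebraic geometry}, Springer-Verlag, 1998.

\bibitem{B} J. Bourgain, \emph{Averages in the plane over convex curves and maximal operators}, J. Anal. Math. {\bf 47} (1986), 69--85.

\bibitem{CCG} A. Chang, M. Chen, S. Guo, M. Shen, T. Yang, J. Zahl, \emph{On planar Nikodym-type sets}, arXiv:2609.39217.

\bibitem{Ch} M. Chen, \emph{Sharp $L^p$ estimates for the strong spherical maximal operator}, arXiv:2609.32421.

\bibitem{CGY} M. Chen, S. Guo, T. Yang, \emph{A multi-parameter cinematic curvature}, arXiv:2306.01606.

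\bibitem{E} M. B. Erdo\u{g}an, \emph{Mapping properties of the elliptic maximal function}, Rev. Mat. Iberoamericana {\bf 19} (2003), 221--234.

\bibitem{HZ} J. Hickman, J. Zahl, \emph{Improved $L^p$ bounds for the strong spherical maximal operator}, arXiv:2502.02795.

\bibitem{KR} N. H. Katz, K. M. Rogers, \emph{On the polynomial Wolff axioms}, Geom. Funct. Anal. {\bf 28} (2018), 1706--1716.

\bibitem{KW} L. Kolasa, T. Wolff, \emph{On some variants of the Kakeya problem}, Pacific J. Math. {\bf 190} (1999), 111--154.

\bibitem{LL} J. Lee, S. Lee, \emph{$L^p$ maximal bound and Sobolev regularity of two-parameter averages over tori}, arXiv:2210.13377.

\bibitem{LLO} J. Lee, S. Lee, S. Oh, \emph{The elliptic maximal function}, arXiv:2305.16221.

\bibitem{LLO2} J. Lee, S. Lee, S. Oh, \emph{$L^p$ bound on the strong spherical maximal function}, Proc. Amer. Math. Soc. (2025).

\bibitem{LLO3} J. B. Lee, S. Lee, J. Oh, \emph{The strong $\ell^r$ spherical maximal function}, arXiv:2610.04968.

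\bibitem{M} J. M. Marstrand, \emph{Packing circles in the plane}, Proc. London Math. Soc. {\bf 55} (1987), 37--58.

\bibitem{Sch} W. Schlag, \emph{A generalization of Bourgain's circular maximal theorem}, J. Amer. Math. Soc. {\bf 10} (1997), 103--122.

\bibitem{SS} W. Schlag, C. D. Sogge, \emph{Local smoothing estimates related to the circular maximal theorem}, Math. Res. Lett. {\bf 4} (1997), 1--15.

\bibitem{St} E. M. Stein, \emph{Maximal functions: spherical means}, Proc. Nat. Acad. Sci. USA {\bf 73} (1976), 2174--2175.

\bibitem{Z} J. Zahl, \emph{On maximal functions associated to families of curves in the plane}, arXiv:2307.05894.

\end{thebibliography}

\end{document}
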